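\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[total={17cm,22cm},top=2.5cm,left=2.3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[No Whitney-type criterion for convex $C^m$ extension]{There is no Whitney-type criterion for convex extensions of class $C^m$, $2\le m<\infty$, in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The $1$-jets on a compact subset of $\R^n$ which have a convex extension of class $C^1$ or $C^{1,\omega}$ are characterized by conditions on pairs of points. We prove that no comparable theorem exists at order two: for $n\ge 6$, the $2$-jets which have a convex $C^2$ extension to $\R^n$ do not form a Borel set. In fact there is one smooth function $f$ such that the compact sets on which the jet of $f$ has such an extension form a complete analytic family. The same holds for every finite order $m\ge2$ when $n\geq 9$. It also holds when only the values of $f$ are prescribed, and for the problem of deciding whether a compact set lies on a convex hypersurface of class $C^m$.
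\end{abstract}

\maketitle

\section{Introduction and main results}

An $m$-jet on a compact set $E\subset\R^n$ is a family $(P_x)_{x\in E}$ of polynomials of degree at most $m$. By Whitney's theorem \cite{Whitney}, these are the Taylor polynomials of some $F\in C^m(\R^n)$ exactly when
$$
D^\gamma(P_x-P_y)(x)=o\big(|x-y|^{m-|\gamma|}\big)\quad\text{uniformly for } x,y\in E,\ |\gamma|\le m. \eqno(W^m)
$$
What has to be added to $(W^m)$ if we want $F$ to be convex?

For $m=1$ the answer is known. Write $P_y(x)=f(y)+\langle G(y),x-y\rangle$. Azagra and Mudarra \cite{AM} proved that a convex $C^1$ extension exists if and only if $f$ and $G$ are continuous and
$$
f(x)\ge f(y)+\langle G(y),x-y\rangle\quad\text{for all }x,y\in E,\ \text{ with equality only if } G(x)=G(y).
$$
They also found a two-point inequality which characterizes convex extension of class $C^{1,\omega}$. Azagra, Le Gruyer and Mudarra \cite{ALM} then showed that a convex envelope provides such an extension in every Hilbert space, and deduced an explicit form of the $C^{1,1}$ theorem of Wells \cite{Wells} and Le Gruyer \cite{LeGruyer}. See \cite{AMglobal,Mudarra} for unbounded sets and sharp Lipschitz constants.

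For $m\ge2$ there are results under extra hypotheses. Ghomi \cite{Ghomi} and Yan \cite{Yan} treat data with positive curvature or positive definite Hessian. Azagra and Mudarra \cite{AMsmooth} treat convex sets $E$, completely for $m=\infty$ and with a loss of derivatives for finite $m$. For arbitrary sets the problem has remained open already for $m=2$; the lack of a characterization of the $2$-jets with convex $C^2$ extensions is pointed out in \cite{AH,ADH}. One can also prescribe only the values of the function. Without convexity that problem was solved by Fefferman \cite{Fefferman}, following \cite{Glaeser,BMP}, and Drake \cite{Drake} has obtained a finiteness principle for strongly convex functions of class $C^{1,1}$.

In this paper we show that, from a small dimension on, the desired characterization does not exist.

To give this assertion a meaning, identify a continuous jet with its graph. This is a compact subset of a Euclidean space $Z$, and we equip the nonempty compact sets with the Hausdorff metric. If $R\subset Z^j$ is closed, the requirement that all $j$-tuples of points of the graph belong to $R$ defines a closed set of jets. Hence every criterion assembled from countably many requirements of this kind, by negations and by quantifiers over integers or over rational $\eps$'s and $\delta$'s, defines a \emph{Borel} set of jets. The relations $R$ may be arbitrary and the number $j$ of points need not be bounded. Condition $(W^m)$ and the first order conditions mentioned above are of this type.

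Recall that a subset of a Polish space is \emph{analytic} if it is a continuous image of a Borel subset of a Polish space. An analytic set is \emph{complete} if every analytic subset of $\N^\N$ is its preimage under a continuous map. A complete analytic set is not Borel, and its complement is not analytic; see \cite{Kechris}.

Given $f\in C^\infty(\R^n)$, consider the following two families of nonempty compact sets $E\subset\R^n$:
\begin{align*}
\mathcal J_m(f)&=\{E:\ \text{some convex }F\in C^m(\R^n)\text{ has }D^\gamma F=D^\gamma f\text{ on $E$ for all }|\gamma|\le m\},\\
\mathcal V_m(f)&=\{E:\ \text{some convex }F\in C^m(\R^n)\text{ has }F=f\text{ on }E\}.
\end{align*}
Put $n(2)=6$, $n(3)=8$, $n(m)=7$ for even $m\ge4$, and $n(m)=9$ for odd $m\ge5$.

\begin{theorem}\label{main}
Let $2\le m<\infty$ and $n\ge n(m)$. There exists a compactly supported $f\in C^\infty(\R^n)$ such that both $\mathcal J_m(f)$ and $\mathcal V_m(f)$ are complete analytic.
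\end{theorem}

The graph of the jet of $f$ over $E$ depends continuously on $E$, so we obtain the following.

\begin{corollary}
Let $2\le m<\infty$ and $n\ge n(m)$. No Borel condition characterizes the $m$-jets on compact subsets of $\R^n$ which have a convex extension of class $C^m$. The same is true for functions in place of jets.
\end{corollary}

There is also a purely geometric version.

\begin{theorem}\label{bodies}
Let $2\le m<\infty$ and $n\ge n(m)$. The compact subsets of $\R^{n+1}$ which lie on the boundary of some compact convex body of class $C^m$ form a complete analytic family.
\end{theorem}

Here is the idea for $m=2$. The data can force every convex extension to be affine on each cube of a family indexed by a real parameter $s$. They need not determine the Hessian in the directions transversal to a cube, and this unknown is a function on the cube, so it has infinitely many degrees of freedom. We single out a sequence $\Lambda_0(s),\Lambda_1(s),\dots$ of them. They are continuous in $s$ because the extension is $C^2$. One additional data point on a given cube imposes, on that cube, the implication
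$$
\Lambda_{d-1}(s)>0\ \Longrightarrow\ \Lambda_d(s)>0,
$$
and a different one imposes $\Lambda_d(s)=0$. If $\Lambda_0$ is positive on one cube, it is positive on all cubes close enough to it. There $\Lambda_1$ can be forced to be positive, and so on. How close is close enough depends on the extension. Thus an extension has to make infinitely many successive choices, and we arrange that they amount to the choice of an infinite branch of a prescribed tree.

By contrast, the unknown in the refinement procedures of \cite{Glaeser,BMP,Fefferman} is a polynomial at a point, and finite dimensionality makes those procedures stop after a bounded number of steps. Dimension plays a similar role in the theory of continuous selections \cite{Brown}. Ruling out a criterion by computing descriptive complexity is a classical method, which goes back at least to Mazurkiewicz \cite{Maz}. The use of trees, of smooth maxima and of the partial Legendre transform below is standard. The new point is the realization of the above implications by convex functions.

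Section 2 derives Theorem \ref{main} from the existence of a configuration that we call a chain. Chains of even and odd order are constructed in Sections 3 and 4. Theorem \ref{bodies} is proved in Section 5.

\section{Coding trees by convex extension problems}

We fix a smooth maximum $M(u,v)=\frac12\big(u+v+\theta(u-v)\big)$, where $\theta\in C^\infty(\R)$ is convex and $\theta(t)=|t|$ for $|t|\ge1$; see \cite{Azagra}. If $u,v$ are convex functions, so is $M(u,v)$, and $M(u,v)=\max\{u,v\}$ wherever $|u-v|\ge1$. We write $D_h^2u=\langle D^2u\,h,h\rangle$.

\begin{lemma}\label{convexfacts}
$(i)$ Let $K$ be a cube or a segment, and let $y_0$ be a point of its relative interior. There is $C>0$ such that every convex $u:K\to\R$ satisfies $\sup_K|u|\le C\max|u(y)|$, the maximum being taken over $y_0$ and the vertices of $K$.

$(ii)$ A convex $C^m$ function on an open convex neighborhood of a compact convex set $K\subset\R^n$ agrees near $K$ with a convex function in $C^m(\R^n)$.
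\end{lemma}

\begin{proof}
$(i)$ The values at the vertices bound $u$ from above. There is a fixed $t\in(0,1)$ such that for every $y\in K$ we can write $y_0=ty+(1-t)y^*$ with $y^*\in K$. This bounds $u(y)$ from below.

$(ii)$ Call the function $F$, and let $K'$ be a compact convex neighborhood of $K$ in its domain. By mollifying the distance to a small convex neighborhood of $K$, we get a smooth convex $g$ which vanishes near $K$ and is positive on $\partial K'$. For suitable $N_1,N_2>0$, the function $G=N_2g-N_1$ satisfies $G<F-1$ near $K$ and $G>F+1$ near $\partial K'$. Take $M(F,G)$ on $K'$ and $G$ elsewhere.
\end{proof}

Fix a smooth function $\varrho\ge0$ with compact support in $(0,1)$ and integral $1$. For a bounded continuous $c:\R\to\R$ put
$$
\tilde c(s,\xi)=\int_0^1c(s-|\xi|t)\varrho(t)\,dt,\qquad (s,\xi)\in\R\times\R^k .
$$

\begin{lemma}\label{mollify}
Let $H$ be a homogeneous polynomial of degree $m$ on $\R^k$. Then $\tilde c(s,\xi)H(\xi)$ is of class $C^m$, its Taylor polynomial of order $m$ at $(s_0,0)$ is $c(s_0)H(\xi)$, and its $C^m$ norm on $\{|\xi|\le1\}$ is at most $C_H\sup|c|$.
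\end{lemma}

\begin{proof}
For $\xi\ne0$ the function $\tilde c$ is smooth. Differentiating the kernel gives, for every constant $A$,
$$
|D^j(\tilde c-A)(s,\xi)|\le C_j|\xi|^{-j}\sup_{[s-|\xi|,s]}|c-A|.
$$
With $A=c(s_0)$, this shows that the derivatives of order $j\le m$ of $(\tilde c-c(s_0))H$ are $o(|\xi|^{m-j})$ as $(s,\xi)\to(s_0,0)$. So the derivatives of $\tilde cH$ up to order $m$ extend continuously to $\xi=0$, with the stated values, and $\tilde cH\in C^m$. With $A=0$ we get the bound.
\end{proof}

From now on $Q=[-8,8]^l$ and $Q'=[-9,9]^l$. We will consider functions of $(\xi,y)\in\R^k\times Q'$, and we say that such a function \emph{vanishes at $y$} if it vanishes at $(\xi,y)$ for all $\xi$.

\begin{definition}\label{chain}
A \emph{chain of order $m$} in $\R^k\times\R^l$ consists of:
\begin{itemize}
\item functions $B,w_0,w_1,\dots$ which are polynomials in $\xi$ with coefficients in $C^\infty(Q')$, such that $B$ has no terms of degree less than $2$ and each $w_d$ is homogeneous of degree $m$;
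\item a set $Y\subset Q$ containing the center and the vertices of $Q$, points $z_d\in Q$ for $d\ge0$, and points $v_d(\eps)\in Q$ for $d\ge1$ and $0<\eps\le\frac1{10}$, such that $z_0$ is at positive distance from the union of $Y$ and all the other points;
\item an operator $\partial=\pm D_\xi^\gamma$ with $|\gamma|=m$ and $\partial w_0(0,z_0)>0$.
\end{itemize}
They must have the following properties.
\begin{itemize}
\item[(a)] $B(\xi,\cdot)$ is convex on $Q'$ for all $\xi$. For each $d$ there is $\eta>0$ such that the same is true of $B+\eta w_d$.
\item[(b)] Each $w_j$ vanishes on $Y$, at $z_d$ for $d>j$, and at $v_d(\eps)$ for $d>j+1$. Moreover $w_{d-1}+\kappa(\eps)w_d$ vanishes at $v_d(\eps)$, where $\kappa(\eps)>0$ and $\kappa(\eps)\to0$ as $\eps\to0$.
\item[(c)] Let $W(\xi,y)$ be of class $C^m$ near $\{0\}\times Q$ and convex in $y\in Q$. Suppose that $W-B=o(|\xi|^m)$ at each point of $Y$ and at one point $v_d(\eps)$. Then
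$$
\partial(W-B)(0,z_{d-1})>0\quad\Longrightarrow\quad \partial(W-B)(0,z_d)>0 .
$$
\end{itemize}
\end{definition}

A chain remains a chain if we add to $\xi$ coordinates on which nothing depends: to verify (c), set the new coordinates equal to zero. Therefore Theorem \ref{main} follows from the next result together with Propositions \ref{even} and \ref{odd}.

\begin{theorem}\label{reduction}
Let $m\ge2$. If there is a chain of order $m$ in $\R^k\times\R^l$, then the conclusion of Theorem \ref{main} holds for $n=1+k+l$.
\end{theorem}

\begin{proof}
For every $f$, both families are projections of closed sets of pairs $(E,F)$, with $F$ in the Polish space $C^m(\R^n)$. Hence they are analytic.

Let $\N=\{0,1,\dots\}$. A \emph{tree} is a nonempty set of finite sequences in $\N$ which is closed under taking initial segments. It is \emph{ill-founded} if it has a branch, that is, an infinite sequence all of whose initial segments belong to it. In the space of trees, with the topology of pointwise convergence of indicator functions, the ill-founded trees form a complete analytic set \cite[Theorem 27.1]{Kechris}. So it is enough to find $f$ and continuous maps $T\mapsto E_T$ and $T\mapsto E'_T$ such that
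\begin{equation}\label{goal}
T\text{ is ill-founded}\iff E_T\in\mathcal J_m(f)\iff E'_T\in\mathcal V_m(f).
\end{equation}

\medskip\noindent{\bf Step 1. Trees and intervals.}
We write $|\sigma|$ for the length of a finite sequence $\sigma=(\sigma(0),\dots,\sigma(|\sigma|-1))$, $\sigma i$ for $\sigma$ followed by $i$, and $\sigma^-$ for $\sigma$ without its last term. For a tree $T$ let
$$
T^*=\{\sigma:\ \text{there is }\tau\in T\text{ with }|\tau|=|\sigma|\text{ and }\tau(j)\le\sigma(j)\text{ for all }j<|\sigma|\}.
$$
If $T^*$ has a branch $\pi$, then $\{\tau\in T:\tau(j)\le\pi(j)\text{ for all }j<|\tau|\}$ is an infinite, finitely branching tree. By K\"onig's lemma, $T$ is then ill-founded.

Define intervals $I_\sigma=[s_\sigma-\delta_\sigma,s_\sigma+\delta_\sigma]$ by
$$
s_\emptyset=0,\quad\delta_\emptyset=1,\qquad s_{\sigma i}=s_\sigma+2^{-i-1}\delta_\sigma,\quad \delta_{\sigma i}=2^{-i-4}\delta_\sigma .
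$$
The intervals $I_{\sigma i}$, $i\in\N$, are disjoint, lie in $(s_\sigma,s_\sigma+\delta_\sigma)$ and converge to $s_\sigma$. Only finitely many $\delta_\sigma$ exceed any given positive number. Put
$$
J_\sigma=[s_\sigma-\delta_\sigma/2,\,s_\sigma],\qquad N_\sigma=[s_\sigma-\delta_\sigma/8,\,s_\sigma]\times\{|\xi|\le\delta_\sigma/8\}.
$$
The values of $\tilde c$ on $N_\sigma$ depend only on the values of $c$ on $J_\sigma$.

\medskip\noindent{\bf Step 2. The function $f$.}
Write $p=(s,\xi)$ and $P=[-3,3]\times\{|\xi|\le1\}$. By (a) and Lemma \ref{mollify} we can choose $\eta_d>0$ so small that $B+2^{d+1}\eta_dw_d$ is convex in $y$, and that $\|\tilde c\,w_d\|_{C^m(P\times Q')}\le2^{-d}$ whenever $\sup|c|\le\eta_d$. For any continuous functions $c_d:\R\to[0,\eta_d]$, the function
\begin{equation}\label{W}
W(p,y)=B(\xi,y)+\sum_{d\ge0}\tilde c_d(s,\xi)\,w_d(\xi,y)=\sum_{d\geq 0}2^{-d-1}\big(B+2^{d+1}\tilde c_dw_d\big)
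\end{equation}
is then of class $C^m$ on $P\times Q'$ and convex in $y$. Its $C^m$ norm is bounded independently of the $c_d$.

Take $\psi\in C^\infty(\R^l)$ with $\psi(z_0)=1$ which vanishes on $Y$, at all the $v_d(\eps)$ and at the $z_d$ with $d\ge1$. Set
$$
W_*=B+\eta_0\,\psi\,w_0 .
$$
Fix $\nu>0$ such that $\nu|\nabla_pW|\le\frac18$ and $\nu\|D_p^2W\|\le\frac12$ on $P\times Q'$, for $W=W_*$ and for all functions \eqref{W}. For these $W$ define
$$
\mathcal LW(x,y)=\max_{p\in P}\Big\{\langle p,x\rangle-\tfrac12|p|^2+\nu W(p,y)\Big\},\qquad x\in(-2,2)\times\{|\xi|<\tfrac12\},\quad y\in\operatorname{int}Q'.
$$
The expression in braces is strictly concave in $p$. By the contraction principle, the equation
\begin{equation}\label{critical}
p=x+\nu\nabla_pW(p,y)
\end{equation}
has a unique solution $p(x,y)$, which is interior to $P$ and is the maximizer. It is of class $C^{m-1}$, and $\nabla\mathcal LW=(p,\nu\nabla_yW(p,y))$. Hence $\mathcal LW$ is of class $C^m$, and its $m$-jet at $(x,y)$ is determined by the $m$-jet of $W$ at $(p(x,y),y)$. If $x=(s,0)$ then $p(x,y)=x$, because $W$ and $\nabla_pW$ vanish for $\xi=0$. If $W$ is convex in $y$ then $\mathcal LW$ is convex, being a supremum of convex functions of $(x,y)$.

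The function $\mathcal LW_*$ is of class $C^\infty$. Let $f\in C^\infty(\R^n)$ have compact support and agree with $\mathcal LW_*$ near
$$
K=[-\tfrac32,\tfrac32]\times\{|\xi|\le\tfrac14\}\times Q .
$$
On the set $K_0=[-1,1]\times\{0\}\times Q$ we have
\begin{equation}\label{fonK0}
f(s,0,y)=\tfrac12s^2,\qquad\nabla_xf(s,0,y)=(s,0),\qquad D_x^2f(s,0,y)>0 .
\end{equation}

\medskip\noindent{\bf Step 3. The compact sets.}
Put $A_\emptyset=\eta_0$. For $\sigma\neq\emptyset$, choose inductively $\eps_\sigma\in(0,\frac1{10}]$ so small that
$$
A_\sigma:=\kappa(\eps_\sigma)A_{\sigma^-}\le\eta_{|\sigma|}\delta_\sigma .
$$
These numbers do not depend on any tree. Given a tree $T$, let $\mathcal S_T$ consist of the following pairs:
\begin{gather*}
(\emptyset,z_0);\qquad \big(\sigma,v_{|\sigma|}(\eps_\sigma)\big)\ \text{ for }\sigma\ne\emptyset;\\
(\sigma,z_{|\sigma|+1})\ \text{ for all }\sigma;\qquad(\sigma,z_{|\sigma|})\ \text{ for }\sigma\notin T^* .
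\end{gather*}
Let $D_T$ be the closure of
$$
\Big([-1,1]\times\{|\xi|\le\tfrac18\}\times Y\Big)\ \cup\bigcup_{(\sigma,y)\in\mathcal S_T}N_\sigma\times\{y\},
$$
and define two compact subsets of $K$ by
$$
E_T=\{(s,0,y):(s,\xi,y)\in D_T\},\qquad E'_T=\big\{\big(p-\nu\nabla_pW_*(p,y),\,y\big):(p,y)\in D_T\big\}.
$$

Only the pairs of the last kind depend on $T$. The piece $N_\sigma\times\{z_{|\sigma|}\}$ lies within distance $16\delta_\sigma$ of the point $(s_{\sigma^-},0,z_{|\sigma|})$, which belongs to every $D_T$. Also, whether $\sigma\in T^*$ depends on the membership in $T$ of finitely many sequences. It follows that $D_T$, and therefore $E_T$ and $E'_T$, depend continuously on $T$.

\medskip\noindent{\bf Step 4. A branch gives an extension.}
Let $\pi$ be a branch of $T$. Call $\sigma$ \emph{active} if $\sigma(j)\ge\pi(j)$ for all $j<|\sigma|$. Active sequences belong to $T^*$. For each active $\sigma$ take a continuous $\chi_\sigma:\R\to[0,1]$, supported in $I_\sigma$, such that
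$$
\chi_\sigma=1\ \text{ on $J_\sigma$ and on $I_{\sigma i}$ for }i\ge\pi(|\sigma|),\qquad \chi_\sigma=0\ \text{ on $I_{\sigma i}$ for }i<\pi(|\sigma|).
$$
Let $c_d=\sum A_\sigma\chi_\sigma$, the sum being over the active $\sigma$ of length $d$. The terms have disjoint supports and $A_\sigma\le\eta_d\delta_\sigma$. So $c_d$ is continuous, with values in $[0,\eta_d]$. Define $W$ by \eqref{W}.

We claim that
\begin{equation}\label{match}
\sum_jc_j(s)\,w_j(\cdot,y)=\eta_0\psi(y)\,w_0(\cdot,y)\qquad\text{if }(\sigma,y)\in\mathcal S_T\text{ and }s\in J_\sigma .
\end{equation}
On $J_\sigma$, only the functions $\chi_\tau$ with $\tau$ an initial segment of $\sigma$ can be nonzero. This gives \eqref{match} for $(\emptyset,z_0)$. For the other pairs the right side is zero. Put $d=|\sigma|$.

If $\sigma$ is active, the left side is $\sum A_\tau w_{|\tau|}$, summed over all initial segments $\tau$ of $\sigma$, including $\sigma$. By (b) it vanishes at $z_{d+1}$. When $d\geq1$, it reduces at $v_d(\eps_\sigma)$ to $A_{\sigma^-}(w_{d-1}+\kappa(\eps_\sigma)w_d)$, which vanishes there. There is no pair of the last kind, since $\sigma\in T^*$.

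If $\sigma$ is not active, let $\tau$ be its longest active initial segment. Then $|\tau|\le d-1$ and $\chi_\tau=0$ on $I_\sigma$. Hence only the $w_j$ with $j\le d-2$ occur on the left side, and they vanish at $v_d(\eps_\sigma)$, $z_d$ and $z_{d+1}$. This proves the claim.

The identity in \eqref{match} also holds for all $s$ when $y\in Y$. By Lemma \ref{mollify} and continuity, $W$ and $W_*$ have the same $m$-jet, in all the variables, at every point of $E_T$. Thus the same is true of $\mathcal LW$ and $f$.

Furthermore, $W(\cdot,y)=W_*(\cdot,y)$ on $N_\sigma$ if $(\sigma,y)\in\mathcal S_T$, and on $P$ if $y\in Y$. These sets are the closures of their interiors, so $W=W_*$ and $\nabla_pW=\nabla_pW_*$ on $D_T$. By \eqref{critical}, $\mathcal LW=f$ on $E'_T$. Applying Lemma \ref{convexfacts}$(ii)$ to $\mathcal LW$ and $K$, we conclude that $E_T\in\mathcal J_m(f)$ and $E'_T\in\mathcal V_m(f)$.

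\medskip\noindent{\bf Step 5. An extension gives a branch.}
Let $F$ be convex and $C^m$ on a convex neighborhood of $K_0$. Suppose either that $F$ and $f$ have the same $m$-jet on $E_T$, or that $F=f$ at all points of $E'_T$ close to $K_0$. In both cases
\begin{equation}\label{xjets}
D_x^\gamma F(s,0,y)=D_x^\gamma f(s,0,y)\qquad(|\gamma|\le m)
\end{equation}
whenever $|s|\le1$ and $y\in Y$, and whenever $s=s_\sigma$ with $(\sigma,y)\in\mathcal S_T$. In the second case this holds because $p\mapsto p-\nu\nabla_pW_*(p,y)$ is a local diffeomorphism fixing $(s,0)$, so that $F(\cdot,y)=f(\cdot,y)$ on an open set whose closure contains $(s,0)$.

Fix $s\in[-1,1]$, and consider the convex function
$$
G(h,y)=F\big((s,0)+h,\,y\big)-\tfrac12s^2-\langle(s,0),h\rangle .
$$
By \eqref{fonK0}, \eqref{xjets} and Lemma \ref{convexfacts}$(i)$, we have $G(0,\cdot)=0$ on $Q$. Also $G(h,0)\ge c|h|^2$ for small $h$, with $c>0$. Hence, for $y\in Q$ and small $h$,
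$$
G(h,y)=G(h,y)+G(0,-y)\ge2G(h/2,0)\ge\tfrac c2|h|^2 .
$$
Thus $\nabla_xF(s,0,y)=(s,0)$ and $D_x^2F>0$ on all of $K_0$. By the implicit function theorem and convexity, the formula
$$
\nu W(p,y)=\tfrac12|p|^2+\min_x\{F(x,y)-\langle p,x\rangle\}
$$
defines a function $W$ of class $C^m$ near $K_0$. It is convex in $y$, because it comes from minimizing a jointly convex function in $x$. For fixed $y$, this formula is the local inverse of $\mathcal L$. So at the points where \eqref{xjets} holds, $W$ and $W_*$ have the same derivatives in $p$ up to order $m$.

Consider the continuous functions
$$
\Lambda_d(s)=\partial(W-B)(s,0,z_d),\qquad s\in[-1,1].
$$
We have $\Lambda_0(s_\emptyset)=\eta_0\,\partial w_0(0,z_0)>0$. If $|\sigma|=d\ge1$, property (c) applied to $W(s_\sigma,\cdot,\cdot)$ shows that $\Lambda_{d-1}(s_\sigma)>0$ implies $\Lambda_d(s_\sigma)>0$. Finally, $\Lambda_{|\sigma|}(s_\sigma)=0$ if $\sigma\notin T^*$.

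Suppose that $\Lambda_{|\sigma|}(s_\sigma)>0$. Since $s_{\sigma i}\to s_\sigma$, there is $i$ with $\Lambda_{|\sigma|}(s_{\sigma i})>0$, and then $\Lambda_{|\sigma|+1}(s_{\sigma i})>0$. Starting from $\emptyset$, we obtain an infinite sequence all of whose initial segments $\sigma$ satisfy $\Lambda_{|\sigma|}(s_\sigma)>0$. This sequence is a branch of $T^*$, so $T$ is ill-founded by Step 1. This proves \eqref{goal}.
\end{proof}

\section{Chains of even order}

Fix a convex $\Theta\in C^\infty(\R)$ with $\Theta=0$ on $(-\infty,0]$ and $\Theta'>0$ on $(0,\infty)$. The function $\Theta(|y-y_0|^2-r^2)$ is convex, vanishes on the closed ball of center $y_0$ and radius $r$, and has positive definite Hessian outside that ball. We write $y'=(y_1,y_2)$, identify $\R^2$ with $\R^2\times\{0\}\subset\R^l$, and put $\Sigma=[-9,9]^2$.

The following lemma will be used for both parities of $m$.

\begin{lemma}\label{flat}
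Let $K_1,K_2,\ldots\subset\Sigma\cap\{y_1>0\}$ be compact convex sets whose projections on the first axis are pairwise disjoint and decrease to $0$. Let $k_j\in C^\infty(\Sigma)$ be convex, vanish on $K_j$, and have positive definite Hessian off $K_j$. Then there is a convex $\alpha\in C^\infty(\Sigma)$ such that:
\begin{itemize}
\item[$(i)$] $\alpha$ is affine on each $K_j$;
\item[$(ii)$] $D^2\alpha>0$ at every point of $\{y_1>0\}\setminus\bigcup_jK_j$;
\item[$(iii)$] $D^2\alpha\ge c_jD^2k_j$ near $K_j$, for some $c_j>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Cover $\Sigma\cap\{y_1>0\}$ by closed vertical strips $S_j$, where $S_j$ is a neighborhood of $K_j$ at positive distance from $\bigcup_{i\ne j}K_i$. Let $\alpha_j=M(M(k_j,\ell_j^+),\ell_j^-)$, where $\ell_j^\pm$ are steep affine functions of $y_1$. They can be chosen so that $\alpha_j=k_j$ on $S_j\cap\Sigma$, $\alpha_j=\ell_j^+$ on the sets $K_i$ to the right of $S_j$, and $\alpha_j=\ell_j^-$ on those to the left. Take $\alpha=\sum_jc_j\alpha_j$, with $c_j>0$ so small that the series converges in $C^\infty(\Sigma)$.
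\end{proof}

\begin{proposition}\label{even}
There is a chain of order $2$ in $\R^2\times\R^3$, and a chain of every even order $m\ge4$ in $\R^3\times\R^3$.
\end{proposition}

\begin{proof}
Write $\xi=(\mu,a,b)$. If $m=2$, omit the variable $\mu$ and read $\mu^{m-2}$ as $1$. For $d\ge0$ put
$$
z_d=4^{-d}(1,0),\qquad v_d(\eps)=4^{-d}(1-\eps,1),\qquad v'_d=4^{-d}(1,-1),\qquad H_d=4^{-d}H_0,
$$
where $H_0$ is the closed disc of center $(\frac52,0)$ and radius $2$. For $d\ge1$, the disc $H_d$ contains $z_{d-1}$, $v_d(\eps)$ and $v'_d$, and $z_d$ is a convex combination of these three points with positive weights.

The projection of $H_d$ on the first axis is $4^{-d}[\frac12,\frac92]$, which is disjoint from that of $H_{d+2}$. So we can apply Lemma \ref{flat} to the discs of even index, obtaining a function $\alpha$, and to those of odd index, obtaining a function $\beta$. Let $\rho(y)=\Theta(|y|^2-25)$ for $y\in\R^3$; it vanishes on all the discs. Define
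$$
B=\mu^{m-2}\big(\alpha(y')a^2+\beta(y')b^2+\rho(y)(a+b)^2\big),\qquad\partial=-D_\mu^{m-2}D_a^2 .
$$
Let $Y$ consist of the center and the vertices of $Q$, the points $v'_d$, and the points $(z_d,y_3)$ with $y_3\in\{-7,7,8\}$, for all $d\geq0$.

To define the $w_d$ we use four smooth functions. For $i=0,1$, let $g_i\in C^\infty(\R^2)$ be supported within distance $\frac1{20}$ of $H_i$, with
\begin{align*}
g_0&=\frac{y_1^2-16}{15}+\frac{y_2^2-y_2}{2}&&\text{near }H_0,\\
g_1&=C_0\Big(\tfrac14-y_1+\delta\,\Theta\big(|y'|^2-\tfrac3{20}\big)\Big)&&\text{near }H_1.
\end{align*}
Here $\delta>0$ is small and $C_0>0$ is chosen so that $g_1(z_0)=-1$. Let $\varphi\in C^\infty(\R^2)$ equal $1$ near $H_0\cap H_1$ and have support in $(\frac25,\frac65)\times(-\frac45,\frac45)$. Let $\zeta\in C^\infty(\R)$ vanish on $[-6,6]$ and equal $1$ outside $(-7,7)$. Set
$$
w_0=\mu^{m-2}\big(g_0(y')a^2+g_1(y')b^2-2\varphi(y')ab+\varphi(y')\zeta(y_3)(a+b)^2\big).
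$$
We obtain $w_d$ from $w_0$ by replacing $y'$ with $4^dy'$ and, if $d$ is odd, interchanging $a$ and $b$. At $z_0$ we have $w_0=-\mu^{m-2}(a+b)^2$, so $\partial w_0(0,z_0)>0$.

\medskip\noindent{\bf Proof of (a).}
Clearly $B$ is convex in $y$. Let $d$ be even; the odd case is symmetric. We keep the names $g_0,g_1,\varphi$ for the dilated functions. Up to the factor $\mu^{m-2}\ge0$, the function $B+\eta w_d$ is
\begin{equation}\label{foursum}
(\alpha+\eta g_0)a^2-2\eta\varphi\,ab+(\beta+\eta g_1)b^2+(\rho+\eta\varphi\zeta)(a+b)^2 .
\end{equation}
The last term is convex on $Q'$ for small $\eta$, because $D^2\rho>0$ on the support of $\varphi\zeta$.

Let $S=\supp D^2\varphi$. This compact set misses $H_d\cap H_{d+1}$ and all the discs other than $H_d$ and $H_{d+1}$. So we can write $S=S_0\cup S_1$, where $S_0$ and $S_1$ are compact, $S_0$ misses $H_d$, and $S_1$ misses $H_{d+1}$.

The function $g_0$ is convex near $H_d$, and $D^2g_0>0$ on $S\cap H_d$. At all points of $(S\cup\supp g_0)\setminus H_d$ we have $D^2\alpha>0$. By compactness there is $c>0$ such that, for all small $\eta>0$,
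$$
D^2(\alpha+\eta g_0)\ge0\ \text{ on }\Sigma,\qquad D^2(\alpha+\eta g_0)\ge c\eta I\ \text{ on }S,\qquad D^2(\alpha+\eta g_0)\ge cI\ \text{ on }S_0 .
$$
The same holds for $\beta+\eta g_1$, with $H_{d+1}$ and $S_1$ in place of $H_d$ and $S_0$. Here $D^2g_1>0$ on $S\cap H_{d+1}$ because $(\frac25)^2>\frac3{20}$. Consequently, on $S$ and for small $\eta$,
$$
D_h^2(\alpha+\eta g_0)\,D_h^2(\beta+\eta g_1)\ge c^2\eta|h|^4\ge(\eta D_h^2\varphi)^2 .
$$
Off $S$ we have $D_h^2\varphi=0$. Hence the sum of the first three terms of \eqref{foursum} is convex for all $a,b$.

\medskip\noindent{\bf Proof of (b).}
By scaling it suffices to consider $w_0$, provided that we allow all integer indices for the points. The only points $z_j$, $v'_j$, $v_j(\eps)$ which can lie in the supports of our functions are the following, and the values there are:
\begin{align*}
&g_0(z_{-1})=g_0(v'_0)=0,&&g_0(z_0)=-1,&&g_0(v_0(\eps))\le-1,\\
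&g_1(z_1)=g_1(v'_1)=0,&&g_1(z_0)=-1,&&g_1(v_1(\eps))=C_0\eps/4,
\end{align*}
and $\varphi(z_0)=1$. Thus $w_0$ vanishes at every $v'_j$, on the vertical lines through the $z_j$ with $j\ne0$, at $(z_0,y_3)$ for $|y_3|\ge7$, and at $v_j(\eps)$ for $j\ge2$. Every $w_d$ also vanishes at the center and the vertices of $Q$. At $v_1(\eps)$ we have
$$
w_0=\tfrac14C_0\eps\,\mu^{m-2}b^2,\qquad w_1=g_0(v_0(\eps))\,\mu^{m-2}b^2 .
$$
So (b) holds with $\kappa(\eps)=C_0\eps/(4|g_0(v_0(\eps))|)$.

\medskip\noindent{\bf Proof of (c).}
Let $W$ be as in (c). By Lemma \ref{convexfacts}$(i)$, $W=O(|\xi|^m)$ on $Q$. Hence the part of degree $m$ of its Taylor expansion in $\xi$ is
$$
W_m(\xi,y)=\lim_{t\to0}t^{-m}W(t\xi,y).
$$
This function is convex in $y$, and it agrees with $B$ on $Y$ and at $v_d(\eps)$.

Fix $j$. On the segment $\{(z_j,y_3):-7\le y_3\le8\}$, the function $W_m(\xi,\cdot)-B(\xi,z_j)$ is convex. It equals $\rho\,\mu^{m-2}(a+b)^2$ at the two endpoints and at one interior point. By Lemma \ref{convexfacts}$(i)$,
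$$
|W_m(\xi,z_j)-B(\xi,z_j)|\le C\mu^{m-2}(a+b)^2\qquad\text{for all }\xi .
$$
A polynomial with this bound is divisible by $\mu^{m-2}(a+b)^2$. Comparing degrees, we find a number $L_j$ such that
$$
W_m(\xi,z_j)-B(\xi,z_j)=-L_j\,\mu^{m-2}(a+b)^2 ,
$$
and $\partial(W-B)(0,z_j)$ is a positive multiple of $L_j$.

Now take $\xi=(1,1,0)$ if $d$ is even, and $\xi=(1,0,1)$ if $d$ is odd. Then $B(\xi,\cdot)$ is affine on $H_d$, so $W_m(\xi,\cdot)-B(\xi,\cdot)$ is convex on $H_d$. It takes the values $-L_{d-1}$, $0$, $0$ at $z_{d-1}$, $v_d(\eps)$, $v'_d$, and the value $-L_d$ at $z_d$. Therefore $L_{d-1}>0$ implies $L_d>0$.
\end{proof}

\section{Chains of odd order}

A form of odd degree changes sign with $\xi$, so the preceding inequalities are no longer available. We use this change of sign to produce linear equations instead.

\begin{proposition}\label{odd}
There is a chain of order $3$ in $\R^3\times\R^4$, and a chain of every odd order $m\ge5$ in $\R^4\times\R^4$.
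\end{proposition}

\begin{proof}
Write $\xi=(\mu,\lambda,a,b)$, omitting $\mu$ if $m=3$. In the plane put
$$
z_d=4^{-d}\big(1,(-1)^d\big)\quad(d\geq0),\qquad v_d(\eps)=z_d+\eps(z_d-z_{d-1}),\quad R_d=\big[z_{d-1},v_d(\tfrac1{10})\big]\quad(d\ge1).
$$
The segment $R_d$ projects onto $4^{-d}[\frac7{10},4]$ on the first axis. Prolong it slightly at both ends to a closed segment $R'_d$. We can do this so that consecutive segments $R'_d,R'_{d+1}$ cross transversally at $z_d$ and there are no other intersections.

Let $(u,r)$ be orthonormal coordinates centered at the midpoint of $R_d$, with $R_d=\{|u|\le u_d,\ r=0\}$. For a large constant $L$, the function
$$
k_d=r^2(L+u^2)+\Theta(u^2+r^2-u_d^2)
$$
satisfies on $\Sigma$
\begin{equation}\label{kd}
D_h^2k_d\ge2(L+u^2)h_r^2+8ru\,h_rh_u+2r^2h_u^2\ge h_r^2+r^2h_u^2 .
\end{equation}
It vanishes on $R_d$. Its Hessian is positive definite off $R_d$, by \eqref{kd} if $r\ne0$, and because of the second summand of $k_d$ if $r=0$. Apply Lemma \ref{flat} to the segments of even index and to those of odd index, obtaining $\alpha$ and $\beta$ respectively. Define
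\begin{gather*}
q=\alpha(y')(a+b)^2+\beta(y')(a-b)^2+y_3^2b^2+y_4^2a^2,\\
B=\mu^{m-3}\big(q+\lambda^2(a^2+b^2)|y|^2\big),\qquad\partial=D_\mu^{m-3}D_\lambda D_aD_b .
\end{gather*}
The terms of $B$ have degrees $m-1$ and $m+1$ in $\xi$. Let $Y$ consist of the center and the vertices of $Q$, and of the points $(y',t,0)$ and $(y',0,t)$ with $y'\in[-8,8]^2$ and $t\in\{-7,7,8\}$.

For $d\ge0$, consider the function on $\bigcup_jR'_j$ which is affine on each $R'_j$, equals $1$ at $z_d$, and vanishes at the other $z_j$. Near each point of this union it is the restriction of an affine function. So a partition of unity extends it to a smooth function $\phi_d$ with compact support in $\{y_1>0\}$. Let $\chi\in C^\infty(\R^2)$ be supported in the unit disc, with $\chi(0)=1$, and put
$$
w_d=\mu^{m-3}\lambda ab\,\phi_d(y')\,\chi(y_3,y_4).
$$
Then $\partial w_0(0,z_0)>0$. Since $\phi_{d-1}(v_d(\eps))=-\eps$ and $\phi_d(v_d(\eps))=1+\eps$, property (b) holds with $\kappa(\eps)=\eps/(1+\eps)$.

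\medskip\noindent{\bf Proof of (a).}
Fix $d$; the constants $C$ may depend on it. The second derivative of $\phi_d$ along $R'_j$ vanishes on that segment. So near $R_j$, in the coordinates $(u,r)$ of that segment,
$$
|D_h^2\phi_d|\le C|h|\,\big(|h_r|+|r|\,|h_u|\big),\qquad h\in\R^2 .
$$
Only finitely many segments meet the support of $\phi_d$. By \eqref{kd} and Lemma \ref{flat}$(ii)$, $(iii)$,
$$
(D_h^2\phi_d)^2\le C|h|^2\min\{D_h^2\alpha,\,D_h^2\beta\}\qquad\text{on }\Sigma .
$$
For $h=(h',h_3,h_4)\in\R^4$ we have
\begin{gather*}
D_h^2q\ge2(a^2+b^2)\min\{D_{h'}^2\alpha,\,D_{h'}^2\beta\}+2b^2h_3^2+2a^2h_4^2,\\
|D_h^2(\phi_d\chi)|\le C|D_{h'}^2\phi_d|+C|h|\big(|h_3|+|h_4|\big).
\end{gather*}
Combining these three estimates gives
$$
|\lambda ab\,D_h^2(\phi_d\chi)|\le C|\lambda|\,(a^2+b^2)^{1/2}\,|h|\,(D_h^2q)^{1/2}\le C\big(D_h^2q+2\lambda^2(a^2+b^2)|h|^2\big).
$$
Since $\mu^{m-3}\ge0$, this says that $|D_h^2w_d|\le C\,D_h^2B$, which implies (a).

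\medskip\noindent{\bf Proof of (c).}
Let $W$ be as in (c). By Lemma \ref{convexfacts}$(i)$, $W=O(|\xi|^{m-1})$ on $Q$. Hence
$$
W(t\xi,y)=t^{m-1}W_{m-1}(\xi,y)+t^mW_m(\xi,y)+o(|t|^m),
$$
where $W_j$ is a form of degree $j$ in $\xi$, and $W_{m-1}$ is convex in $y$. On $Y$ and at $v_d(\eps)$ we have $W_{m-1}=\mu^{m-3}q$ and $W_m=0$. We will use the following observation.
\begin{equation}\label{affine}
\text{If $W_{m-1}(\xi,\cdot)$ is affine on a segment, then so is $W_m(\xi,\cdot)$.}
\end{equation}
Indeed, on such a segment the function $t^{-m}\big(W(t\xi,\cdot)-t^{m-1}W_{m-1}(\xi,\cdot)\big)$ is convex for $t>0$ and concave for $t<0$, and it tends to $W_m(\xi,\cdot)$ as $t\to0$.

Fix $y'\in R_d$. On the segment $\{(y',y_3,0):-7\le y_3\le8\}$, Lemma \ref{convexfacts}$(i)$ gives
$$
|W_{m-1}(\xi,\cdot)-\mu^{m-3}q(\xi,y')|\le C\mu^{m-3}b^2 .
$$
If $b=0$, then $W_{m-1}(\xi,\cdot)$ is constant on this segment. By \eqref{affine}, $W_m(\xi,\cdot)$ is affine there, and hence zero. The same argument applies in the direction $y_4$, with $a$ in place of $b$. A form of degree $m-1$ which is divisible both by $\mu^{m-3}a^2$ and by $\mu^{m-3}b^2$ is zero. We conclude that, on $R_d$,
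$$
W_{m-1}=\mu^{m-3}q\qquad\text{and}\qquad W_m\text{ is divisible by }ab .
$$

Let $L(y')$ be the coefficient of $\mu^{m-3}\lambda ab$ in $W_m(\xi,y')$. It is a fixed positive multiple of $\partial(W-B)(0,y')$. If $b=(-1)^da$, then $q$ is affine on $R_d$, and by \eqref{affine} so is $W_m$. Because $W_m$ is divisible by $ab$, the coefficient of $\mu^{m-3}\lambda a^2$ after this substitution is $(-1)^dL$. Thus $L$ is affine on $R_d$. Since $L(v_d(\eps))=0$, we obtain
$$
L(z_d)=\frac{\eps}{1+\eps}\,L(z_{d-1}),
$$
which proves (c).
\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{Compact subsets of smooth convex hypersurfaces}

\begin{proof}[Proof of Theorem \ref{bodies}]
The boundaries of compact convex bodies of class $C^m$ are exactly the zero sets of the coercive convex functions $G\in C^m(\R^{n+1})$ with $\min G<0$. (Given a body with Minkowski functional $g$ about an interior point, take $G=\Theta(g-\frac12)-\Theta(\frac12)$.) These functions form a Borel set, so our family is analytic.

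Take $f$, $E'_T$ and $K_0$ from the proof of Theorem \ref{reduction}, for a chain with $1+k+l=n$. Let $\Gamma_T$ be the graph of $f$ over $E'_T$; it depends continuously on $T$. It suffices to show that $\Gamma_T$ belongs to our family exactly when $T$ is ill-founded.

If $T$ is ill-founded, let $F\in C^m(\R^n)$ be convex with $F=f$ on $E'_T$. For large $R$, the function
$$
G(z,t)=M\big(F(z)-t,\ |z|^2+t^2-R\big),\qquad(z,t)\in\R^n\times\R,
$$
is coercive, convex and $C^m$, and it equals $F(z)-t$ near $\Gamma_T$. Its zero set is the required hypersurface.

Conversely, let $\Gamma_T\subset\partial V$, where $V$ is a compact convex body of class $C^m$. For $|s|\le1$, the center and the vertices of the cube $Q_s=\{(s,0)\}\times Q\times\{s^2/2\}$ lie on $\partial V$. Hence the tangent hyperplane $\Pi_s$ at the center contains $Q_s$. It follows that $Q_s\subset\partial V$, and that $\Pi_s$ is the tangent hyperplane at every point of $Q_s$.

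Also, $\partial V$ contains the graph of $f(\cdot,0)$ over an open subset of $\R^{1+k}$ whose closure contains $(s,0)$. So $\Pi_s$ contains the tangent space of that graph, as well as the $y$ directions, and therefore it is not vertical. The body lies above $\Pi_s$, since the cubes $Q_{s'}$ with $s'\ne s$ do. Thus $F(z)=\min\{t:(z,t)\in V\}$ is convex and $C^m$ near $K_0$, and $F=f$ at the points of $E'_T$ close to $K_0$. By Step 5 of the proof of Theorem \ref{reduction}, $T$ is ill-founded.
\end{proof}

\section{Final comments}

Our data are very regular: they are restrictions of one $C^\infty$ function. Moreover, $f$ agrees with the $C^\infty$ convex function $\mathcal LB$ on $K$, except where $y$ is close to $z_0$. Nevertheless, the regularity of the convex extensions cannot be controlled.

\begin{proposition}
Let $f$ be the function constructed for Theorem \ref{main}, and let $\omega$ be any modulus of continuity. There is $E\in\mathcal J_m(f)$ such that no convex extension of the $m$-jet of $f$ on $E$ is of class $C^{m,\omega}$ on bounded sets.
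\end{proposition}

\begin{proof}
Fix a closed ball containing $K$ in its interior. Let $\mathcal T_N$ be the set of trees $T$ such that the jet of $f$ on $E_T$ has a convex extension to this ball with $C^{m,\omega}$ norm at most $N$. By the Arzel\`a--Ascoli theorem, $\mathcal T_N$ is closed. By Step 5, it consists of ill-founded trees. The ill-founded trees do not form a Borel set, so one of them lies outside $\bigcup_N\mathcal T_N$.
\end{proof}

We do not claim that the dimensions $n(m)$ are optimal. In particular, we do not know whether convex $C^2$ extension admits a Borel criterion in dimensions $2\le n\le5$. Our argument does not cover $m=\infty$ either, since it depends on the top order derivatives being merely continuous. Finally, our data force the extensions to be affine on cubes of dimension three or four which are not contained in $E$. The results therefore leave room for characterizations under hypotheses that exclude such flat pieces.

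\begin{thebibliography}{99}

\bibitem{Azagra} D. Azagra, \emph{Global and fine approximation of convex functions}, Proc. London Math. Soc. 107 (2013), 799--824.

\bibitem{ADH} D. Azagra, M. Drake and P. Haj\l asz, \emph{$C^2$-Lusin approximation of strongly convex functions}, Invent. Math. 236 (2024); arXiv:2311.03481.

\bibitem{AH} D. Azagra and P. Haj\l asz, \emph{Lusin-type properties of convex functions and convex bodies}, J. Geom. Anal. 31 (2021); arXiv:2011.10279.

\bibitem{ALM} D. Azagra, E. Le Gruyer and C. Mudarra, \emph{Explicit formulas for $C^{1,1}$ and $C^{1,\omega}_{\rm conv}$ extensions of $1$-jets in Hilbert and superreflexive spaces}, J. Funct. Anal. 274 (2018), 3003--3032.

\bibitem{AM} D. Azagra and C. Mudarra, \emph{Whitney extension theorems for convex functions of the classes $C^1$ and $C^{1,\omega}$}, Proc. London Math. Soc. 114 (2017), 133--158.

\bibitem{AMsmooth} D. Azagra and C. Mudarra, \emph{Smooth convex extensions of convex functions}, Calc. Var. Partial Differential Equations 58 (2019); arXiv:1501.05226.

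\bibitem{AMglobal} D. Azagra and C. Mudarra, \emph{Global geometry and $C^1$ convex extensions of $1$-jets}, Anal. PDE 12 (2019); arXiv:1706.09808.

\bibitem{BMP} E. Bierstone, P. Milman and W. Paw\l ucki, \emph{Differentiable functions defined in closed sets. A problem of Whitney}, Invent. Math. 151 (2003), 329--352.

\bibitem{Brown} A. L. Brown, \emph{Set valued mappings, continuous selections, and metric projections}, J. Approx. Theory 57 (1989), 48--68.

\bibitem{Drake} M. K. Drake, \emph{Finiteness principles for smooth convex functions}, arXiv:2402.16232.

\bibitem{Fefferman} C. Fefferman, \emph{Whitney's extension problem for $C^m$}, Ann. of Math. 164 (2006), 313--359.

\bibitem{Ghomi} M. Ghomi, \emph{Strictly convex submanifolds and hypersurfaces of positive curvature}, J. Differential Geom. 57 (2001), 239--271.

\bibitem{Glaeser} G. Glaeser, \emph{\'Etude de quelques alg\`ebres tayloriennes}, J. Analyse Math. 6 (1958), 1--124.

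\bibitem{Kechris} A. S. Kechris, \emph{Classical Descriptive Set Theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{LeGruyer} E. Le Gruyer, \emph{Minimal Lipschitz extensions to differentiable functions defined on a Hilbert space}, Geom. Funct. Anal. 19 (2009), 1101--1118.

\bibitem{Maz} S. Mazurkiewicz, \emph{\"Uber die Menge der differenzierbaren Funktionen}, Fund. Math. 27 (1936), 244--249.

\bibitem{Mudarra} C. Mudarra, \emph{The sharp Whitney extension theorem for convex $C^1$ Lipschitz functions}, arXiv:2602.05642.

\bibitem{Wells} J. C. Wells, \emph{Differentiable functions on Banach spaces with Lipschitz derivatives}, J. Differential Geom. 8 (1973), 135--152.

\bibitem{Whitney} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934), 63--89.

\bibitem{Yan} M. Yan, \emph{Extension of convex function}, J. Convex Anal. 21 (2014), 965--987.

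\end{thebibliography}

\end{document}
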